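\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bfb{{\mathbf b}}
\def\calA{{\mathcal A}} \def\calK{{\mathcal K}} \def\calN{{\mathcal N}} \def\calW{{\mathcal W}}
\def\dbZ{{\mathbb Z}}
\def\grD{{\mathfrak D}} \def\grE{{\mathfrak E}} \def\grm{{\mathfrak m}}
\def\grM{{\mathfrak M}} \def\grN{{\mathfrak N}} \def\grS{{\mathfrak S}}
\def\alp{{\alpha}} \def\bet{{\beta}} \def\gam{{\gamma}} \def\del{{\delta}}
\def\tet{{\theta}} \def\kap{{\kappa}} \def\lam{{\lambda}} \def\Lam{{\Lambda}}
\def\sig{{\sigma}} \def\eps{\varepsilon} \def\bftet{{\boldsymbol \theta}}
\def\le{\leqslant} \def\ge{\geqslant} \def\lap{\lessapprox}
\def\d{{\,{\rm d}}}

\begin{document}
\title[Sums of three cubes]{Large value estimates and sums of three cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
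\begin{abstract} We show that when $N$ is large, more than $N^{0.9465}$ of the natural numbers up to $N$ are sums of three positive cubes. The proof rests on square-root cancellation in the moments of smooth Weyl sums of degree $k$ up to order $1+\sqrt{4k+5}$. The same ideas give the conjectured exponent for the density of sums of three $k$-th powers whenever $k\ge 5$, and show that every large integer is the sum of six cubes and a biquadrate.
\end{abstract}
\maketitle

\section{Introduction} The subject of this paper is the number $\calN(N)$ of natural numbers not exceeding $N$ that are sums of three positive integral cubes. Our main aim is a new lower bound for $\calN(N)$, and we reach it by studying the sets on which smooth Weyl sums are large. The method applies to all higher powers as well, and it has a consequence for Waring's problem with mixed exponents. Throughout, we write
$$\nu=(\sqrt{17}-3)/7=0.160443\ldots .$$

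\begin{theorem}\label{theorem1.1} For each $\eps>0$, one has $\calN(N)\gg N^{1-\nu/3-\eps}$. Here
$$1-\nu/3=(24-\sqrt{17})/21=0.946518\ldots .$$
\end{theorem}

It is conjectured that $\calN(N)\gg N$. Davenport \cite{Dav1939, Dav1950} obtained lower bounds with the exponents $13/15$ and $47/54$, and Vaughan \cite{Vau1986, Vau1989} reached $19/21$ and then $11/12=0.916666\ldots$. The subsequent advances are due to Wooley \cite{Woo1995, Woo2000, Woo2015}, whose exponent $0.91709477$ has remained the record (see the survey \cite{May2026}, and also \cite{Dvd2026}). Theorem \ref{theorem1.1} removes more than a third of the gap between this exponent and $1$. We do not attain the bound $\calN(N)\gg N^{1-\eps}$, which Hooley \cite{Hoo1997} and Heath-Brown \cite{HB1998} derived from an unproved Riemann hypothesis for Hasse--Weil $L$-functions.\par

Behind Theorem \ref{theorem1.1} lies a mean value estimate. Let $\calA(P,R)$ be the set of natural numbers up to $P$ having no prime divisor larger than $R$. With the degree $k\ge 3$ understood, put
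$$f(\alp)=\sum_{1\le x\le P}e(\alp x^k)\quad \text{and}\quad g(\alp)=g(\alp;P,R)=\sum_{x\in \calA(P,R)}e(\alp x^k),$$
where $e(z)=e^{2\pi iz}$.

\begin{theorem}\label{theorem1.2} Let $k=3$. For each $\eps>0$ there is a number $\eta>0$ such that, whenever $2\le R\le P^\eta$, one has
$$\int_0^1|f(\alp)^2g(\alp)^4|\d\alp \ll P^{3+\nu+\eps}.$$
\end{theorem}

The best earlier bound \cite[Theorem 1.2]{Woo2015} has $0.24871567$ in place of $\nu$. This mean value is an input to much of the additive theory of cubes. For instance, Br\"udern and Wooley \cite[Theorems 1.2 and 1.3]{BW2016} estimate $2r$-fold correlations of sums of three cubes, and count the solutions of $r$ linear equations in such sums, in terms of an exponent $\xi=0.0831\ldots$. When $r\ge 3$, the value of $\xi$ enters their proofs only through this mean value, and so one may now take $\xi=\nu/3=0.0534\ldots$.\par

The chief ingredient in the proof of Theorem \ref{theorem1.2} is an essentially best possible estimate for slightly smaller moments. We allow one of the sums to carry arbitrary coefficients, and write
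\begin{equation}\label{1.1}
\phi(\alp)=\sum_{1\le x\le P}c_xe(\alp x^k)\qquad (|c_x|\le 1).
\end{equation}

\begin{theorem}\label{theorem1.3} Let $k\ge 3$ and $2\le s\le 1+\sqrt{4k+5}$. For each $\eps>0$ there is a number $\eta>0$ such that, whenever $2\le R\le P^\eta$, one has
$$\int_0^1|\phi(\alp)|^2|g(\alp)|^{s-2}\d\alp \ll P^{s/2+\eps},$$
uniformly in the coefficients $c_x$. In particular, the $s$-th moment of $g$ is $O(P^{s/2+\eps})$.
\end{theorem}

For $s\le 4$ this follows from Hua's lemma. For cubes we know of no earlier estimate of this strength with $s>4$. The range is now $s\le 5.123\ldots$, whereas the bound for the fifth moment in \cite[Theorem 1.5]{Woo2015} is $O(P^{2.58780854})$. When $k\ge 5$ the range includes the sixth moment, and the analogue of Theorem \ref{theorem1.1} holds with the best possible exponent.

\begin{theorem}\label{theorem1.4} Let $t\ge 3$ and $k\ge t^2-t-1$. Then for each $\eps>0$, the number of natural numbers up to $N$ that are sums of $t$ positive $k$-th powers is $\gg N^{t/k-\eps}$. In particular, this holds for sums of three $k$-th powers whenever $k\ge 5$.
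\end{theorem}

For $t=3$ and large $k$, the determinant method gives an asymptotic formula. Browning and Heath-Brown \cite{BHB2004} achieved this for $k\ge 33$, and Salberger \cite{Sal2005} enlarged the range. As far as we are aware, the exponent $3/k$ was not previously available for degrees as small as $5$.\par

Our last result concerns the representation of all large integers. Seven cubes suffice, by Linnik's theorem, and it is not known whether six do. Br\"udern \cite{Bru1988b} showed that six cubes and two biquadrates are enough (see also the table in the introduction of \cite{BW2000}), and the two biquadrates may be replaced by two sixth powers \cite{BW2001}. We need only one biquadrate.

\begin{theorem}\label{theorem1.5} Every sufficiently large natural number $n$ is the sum of six positive cubes and a positive biquadrate. The number of such representations is $\gg n^{5/4}$.
\end{theorem}

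In the iterative method of Vaughan \cite{Vau1989}, extended to fractional moments by Wooley \cite{Woo1995}, one extracts a factor $w$ of size about $M$ from the smooth variables. One then averages the square of a Weyl sum over the fibres of the map $\alp\mapsto w^k\alp$. The extraction costs a power of $M$, and this stands in the way of square-root cancellation. We work instead on the set where $|g(\alp)|^2>\lam P$, and choose $M$ in terms of $\lam$. Only the large values of the shortened sum then matter, and their scarcity more than repays the cost.\par

An iteration on sets of large values, with an adaptive choice of the extracted factor, is also the basis of the recent proof by Chow and Dietmann \cite{CD2026} that $G(k)\ll k$ in Waring's problem, and of its refinement by Davidson \cite{Dvd2026}. These authors estimate each fibre separately by means of a Gram matrix, and for this the values concerned must be fairly close to the trivial bound. We control the fibres in mean square, and so can treat all values down to the square-root size.\par

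The necessary mean square estimate is prepared in \S2. In \S3 we carry out the iteration and prove Theorems \ref{theorem1.3} and \ref{theorem1.4}. A finer analysis of the fibres is possible for cubes, and in \S4 this leads to Theorems \ref{theorem1.1} and \ref{theorem1.2}. Theorem \ref{theorem1.5} is deduced by the circle method in \S5.\par

The parameters $P$ and $R$ are real numbers not smaller than $2$. We write $A\lap B$ when for each $\eps>0$ there is a number $C$ with $|A|\le CP^\eps R^CB$. Here $C$ may depend on $\eps$, on $k$ and on the orders of the moments under discussion, but on nothing else. Thus $A\lap B$ implies that $A\ll P^{2\eps}B$ whenever $R\le P^\eta$ and $\eta$ is small enough in terms of $\eps$. Variables of summation are natural numbers unless otherwise indicated, and $\|\tet\|$ is the distance from $\tet$ to the nearest integer.

\section{Auxiliary estimates} In this section and the next, the degree $k\ge 3$ is arbitrary. We call a real number $u\ge 1$ {\it diagonal} when
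$$\int_0^1|g(\alp;P,R)|^{2u}\d\alp \lap P^u.$$
By orthogonality and Hua's lemma \cite[Lemma 2.5]{Vau1997}, the number $2$ is diagonal.\par

As in \cite[\S3]{Woo1995}, it is convenient to work with a maximal function. When $1\le U\le P$, put
$$g^*(\gam;U)=\max_{1\le V\le U}\ \max_{2\le Z\le R}|g(\gam;V,Z)|.$$
Orthogonality shows that for $V\le U$ one has
$$g(\gam;V,Z)=\int_0^1g(\gam+\tet;U,Z)\sum_{n\le V^k}e(-n\tet)\d\tet .$$
The sum over $n$ is bounded by $\calK(\tet)=\min\{P^k,\|\tet\|^{-1}\}$, whose integral is $O(\log P)$. Hence, by H\"older's inequality, for each $s\ge 1$ we have
\begin{equation}\label{2.1}
g^*(\gam;U)^s\lap \sum_{2\le Z\le R}\int_0^1|g(\gam+\tet;U,Z)|^s\calK(\tet)\d\tet .
\end{equation}
Given $\kap\ge 1$, we isolate the large values of $g^*$ by putting
$$G(\gam;U,\kap)=\begin{cases}g^*(\gam;U),&\text{when $g^*(\gam;U)^2>\kap U$,}\\ 0,&\text{otherwise.}\end{cases}$$

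\begin{lemma}\label{lemma2.1} Suppose that $u$ is diagonal and $1\le t\le u$. Then
$$\int_0^1G(\gam;U,\kap)^{2t}\d\gam \lap U^t\kap^{t-u}.$$
\end{lemma}

\begin{proof} The integrand is at most $(\kap U)^{t-u}g^*(\gam;U)^{2u}$, and (\ref{2.1}) shows that the integral of $g^*(\gam;U)^{2u}$ is $\lap U^u$.
\end{proof}

We next introduce the function that controls averages over fibres. Let $1\le M\le X\le P$, and let $\bfb=(b_x)$ be a complex sequence with $|b_x|\le 1$. Put
$$\Phi(\gam)=\sum_{M<w\le MR}\ \sum_{r=1}^{w^k}\biggl| \sum_{\substack{x\le X\\ x\equiv r\ ({\rm mod}\ w^k)}}b_xe(\gam x^k/w^k)\biggr|^2.$$
On expanding the square, one sees that $\Phi$ has period $1$, and that
\begin{equation}\label{2.2}
0\le \Phi(\gam)\le XMR+2|F(\gam)|,
\end{equation}
where
\begin{equation}\label{2.3}
F(\gam)=\sum_{M<w\le MR}\ \sum_{\substack{x<y\le X\\ x\equiv y\ ({\rm mod}\ w^k)}}b_y{\overline b}_xe\left(\gam (y^k-x^k)/w^k\right).
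\end{equation}
The following estimate is familiar from the theory of efficient differences (compare \cite[Lemma 2.3]{Vau1989}).

\begin{lemma}\label{lemma2.2} One has
$$\int_0^1|F(\gam)|^2\d\gam \lap X^2M^{1-k}.$$
\end{lemma}

\begin{proof} In (\ref{2.3}) one has $y-x=hw^k$ with $1\le h\le XM^{-k}$, and so there are at most $RX^2M^{1-k}$ terms. By Parseval's identity, it suffices to show that each natural number $n\le P^k$ occurs $\lap 1$ times as a frequency.\par

Suppose then that
$$n=(y^k-x^k)/w^k=h(y^{k-1}+y^{k-2}x+\ldots +x^{k-1}).$$
There are $O(P^\eps)$ choices for the divisor $h$ of $n$. Put $\zeta=e(1/k)$. The number $y-\zeta x$ generates one of the $O(P^\eps)$ ideals of $\dbZ[\zeta]$ that divide $n$. Its conjugates are at most $2P$ in modulus, and hence also at least $(2P)^{-k}$. By Dirichlet's unit theorem, an ideal has $O((\log P)^k)$ generators with this property. Since $k\ge 3$, the number $\zeta$ is not real, and so $y-\zeta x$ determines $x$ and $y$. Finally, the integers $h$, $x$ and $y$ determine $w$.
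\end{proof}

The mean value that governs our iteration is
\begin{equation}\label{2.4}
\Theta(X,M,\kap;\bfb)=X^{-2}\int_0^1G(\gam;X/M,\kap)^2\Phi(\gam)\d\gam .
\end{equation}

\begin{lemma}\label{lemma2.3} Suppose that $u\ge 2$ is diagonal. Then
$$\Theta(X,M,\kap;\bfb)\lap \kap^{1-u}+M^{-(k+1)/2}\kap^{1-u/2}.$$
\end{lemma}

\begin{proof} Put $U=X/M$ and $G(\gam)=G(\gam;U,\kap)$. By (\ref{2.2}), Schwarz's inequality and Lemma \ref{lemma2.2}, the integral in (\ref{2.4}) is
$$\lap XM\int_0^1G(\gam)^2\d\gam +XM^{(1-k)/2}\biggl( \int_0^1G(\gam)^4\d\gam \biggr)^{1/2}.$$
The conclusion follows from the cases $t=1$ and $t=2$ of Lemma \ref{lemma2.1}.
\end{proof}

\section{Large values} Our next task is to pass from the large values of $g$ to those of shorter sums. The extracted factor has to be coprime to the variable in the accompanying sum $\phi$. With this in mind, we associate with (\ref{1.1}) the subsums
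$$\phi_{m,w}(\alp)=\sum_{\substack{x\le P/m\\ (x,w)=1}}c_{mx}e(\alp (mx)^k),$$
and we write $\bfb_m$ for the sequence $(c_{mx})_{x\le P/m}$.

\begin{lemma}\label{lemma3.1} Let $1\le M\le P$ and $\kap\ge 1$, and let $\grE\subseteq [0,1)$ be measurable. Then
$$\int_\grE|\phi g|^2\d\alp \lap \kap MP\max_{w\le MR}\sum_{m\le P}\int_\grE|\phi_{m,w}|^2\d\alp +MP^2\max_{m\le P/M}\Theta(P/m,M,\kap;\bfb_m).$$
\end{lemma}

\begin{proof} We use Vaughan's factorisation of smooth numbers (see \cite[Lemma 10.1]{Vau1989}). Write $\pi(w)$ for the least prime divisor of $w$, and let $\calW$ be the set of $w\in \calA(MR,R)$ with $M<w\le M\pi(w)$. Every $y\in \calA(P,R)$ with $y>M$ has exactly one factorisation $y=wz$ in which $w\in \calW$ and no prime divisor of $z$ exceeds $\pi(w)$. Indeed, one obtains $w$ by multiplying together the prime factors of $y$, in decreasing order, until the product first exceeds $M$.\par

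Expand $\phi(\alp)g(\alp)$ as a double sum, and write its variables as $dx$ and $dy$, with $(x,y)=1$. The terms with $y\le M$ contribute
\begin{equation}\label{3.1}
\sum_{w\le M}\ \sum_{\substack{d\\ dw\in \calA(P,R)}}\phi_{d,w}(\alp)e(\alp (dw)^k).
\end{equation}
In the other terms we write $y=wz$ as above. We keep the condition $(x,w)=1$, and detect the condition $(x,z)=1$ with the M\"obius function. These terms therefore contribute
\begin{equation}\label{3.2}
\sum_{w\in \calW}\ \sum_{d\in \calA(P,R)}\ \sum_{\substack{j\in \calA(P,\pi(w))\\ (j,w)=1}}\mu(j)\phi_{dj,w}(\alp)\,g\Bigl(\alp (djw)^k;\frac{P}{djw},\pi(w)\Bigr).
\end{equation}
Put $m=dj$ and $G_m(\gam)=G(\gam;P/(mM),\kap)$. The last factor in (\ref{3.2}) vanishes unless $m\le P/M$, and since $M<w\le MR$, its modulus is at most
$$g^*\left(\alp (mw)^k;P/(mM)\right)\le \left(\kap RP/(mw)\right)^{1/2}+G_m(\alp (mw)^k).$$
Each $m$ arises from $\lap 1$ pairs $d,j$. Also, in (\ref{3.1}) one has $1\le (P/(dw))^{1/2}$. It follows that
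\begin{equation}\label{3.3}
|\phi(\alp)g(\alp)|\lap (\kap P)^{1/2}\Sigma_0(\alp)+\sum_{m\le P/M}\Sigma_m(\alp),
\end{equation}
where
$$\Sigma_0(\alp)=\sum_{w\le MR}\sum_{m\le P}\frac{|\phi_{m,w}(\alp)|}{(mw)^{1/2}}\quad \text{and}\quad \Sigma_m(\alp)=\sum_{M<w\le MR}|\phi_{m,w}(\alp)|G_m(\alp (mw)^k).$$
By Cauchy's inequality in $m$ and Minkowski's inequality in $w$, we have
\begin{equation}\label{3.4}
\int_\grE\Sigma_0(\alp)^2\d\alp \lap M\max_{w\le MR}\sum_{m\le P}\int_\grE|\phi_{m,w}|^2\d\alp .
\end{equation}

\par Now fix $m\le P/M$ and $w\in (M,MR]$, and write $X=P/m$ and $b_x=c_{mx}$. By periodicity and a change of variable, one has
$$\int_0^1|\phi_{m,w}(\alp)|^2G_m(\alp (mw)^k)^2\d\alp =\int_0^1G_m(\gam)^2\Psi_w(\gam)\d\gam ,$$
where
$$\Psi_w(\gam)=w^{-k}\sum_{a=1}^{w^k}\biggl| \sum_{\substack{x\le X\\ (x,w)=1}}b_xe\Bigl(\frac{(\gam+a)x^k}{w^k}\Bigr)\biggr|^2=\sum_{\substack{l=1\\ (l,w)=1}}^{w^k}\biggl| \sum_{\substack{x\le X\\ x^k\equiv l\ ({\rm mod}\ w^k)}}b_xe\Bigl(\frac{\gam x^k}{w^k}\Bigr)\biggr|^2.$$
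A reduced residue modulo $w^k$ has $O(w^\eps)$ $k$-th roots. We split the last sum over $x$ into residue classes modulo $w^k$ and apply Cauchy's inequality. On summing over $w$, this shows that $\sum_w\Psi_w(\gam)\lap \Phi(\gam)$. Hence, by another application of Cauchy's inequality,
\begin{equation}\label{3.5}
\int_0^1\Sigma_m(\alp)^2\d\alp \lap M(P/m)^2\Theta(P/m,M,\kap;\bfb_m).
\end{equation}
Since $\sum_{m\le P}1/m\lap 1$, the lemma follows from (\ref{3.3}), (\ref{3.4}) and (\ref{3.5}) by Minkowski's inequality.
\end{proof}

If $|g|^2$ is a little larger than $\kap MP$ throughout $\grE$, then the first term in this bound can be absorbed into the left hand side. This observation drives the iteration. We write
$$\psi(u)=\frac{(k+1)u}{k+1+u}.$$

\begin{lemma}\label{lemma3.2} Suppose that $u\ge 2$ is diagonal. Let $\lam\ge 1$, and let $\grE$ be the set of $\alp\in [0,1)$ with $|g(\alp)|^2>\lam P$. Then
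$$\int_\grE|\phi(\alp)|^2\d\alp \lap P\lam^{-\psi(u)}.$$
\end{lemma}

\begin{proof} We may suppose that $\lam\le P$, for otherwise $\grE$ is empty. Let $K$ be the supremum of the integral in question over all sums $\phi$ of the shape (\ref{1.1}). Parseval's identity shows that $K\le P$.\par

For each $w$ and each choice of signs, the coefficient of $e(\alp x^k)$ in $\sum_{m\le P}\pm \phi_{m,w}(\alp)$ is bounded by the number of divisors of $x$. On averaging over the signs, we deduce that
$$\sum_{m\le P}\int_\grE|\phi_{m,w}|^2\d\alp \lap K.$$
We now apply Lemma \ref{lemma3.1} with $M=\kap^{u/(k+1)}$. For this choice, the two terms in the bound of Lemma \ref{lemma2.3} are equal. Given $\eps>0$, therefore, there is a number $\Lam=CP^\eps R^C\ge 1$, independent of $\kap$ and $\lam$, such that
\begin{equation}\label{3.6}
\lam PK\le \sup_\phi \int_\grE|\phi g|^2\d\alp \le \Lam \kap MP\left( K+P\kap^{-u}\right)
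\end{equation}
whenever $\kap\ge 1$ and $M\le P$.\par

When $\lam\ge 2\Lam$, we choose $\kap\ge 1$ so that $\kap M=\lam/(2\Lam)$. Then $M\le P$, and (\ref{3.6}) gives
$$K\le P\kap^{-u}=P(2\Lam/\lam)^{\psi(u)}.$$
When $\lam<2\Lam$, the same bound for $K$ holds because $K\le P$. This proves the lemma.
\end{proof}

In what follows we make repeated use of the sets
$$\grD(\lam)=\{ \alp\in [0,1):\lam P<|g(\alp)|^2\le 2\lam P\}.$$
As $\lam$ runs over the powers of $2$ in $[1,P]$, these cover all points with $|g(\alp)|^2>P$.

\begin{proof}[Proof of Theorem \ref{theorem1.3}] Let $u\ge 2$ be diagonal, and let $0\le t\le \psi(u)$. We apply Parseval's identity where $|g|^2\le P$, and Lemma \ref{lemma3.2} on each of the sets $\grD(\lam)$. Thus
\begin{equation}\label{3.7}
\int_0^1|\phi|^2|g|^{2t}\d\alp \lap P^{1+t}+\sum_\lam (\lam P)^tP\lam^{-\psi(u)}\lap P^{1+t}.
\end{equation}
On taking $\phi=g$, we see that $1+\psi(u)$ is diagonal. The function $\psi$ is increasing, and
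$$1+\psi(u)-u=\frac{k+1+u-u^2}{k+1+u}.$$
The iterates of the map $u\mapsto 1+\psi(u)$, starting from $2$, therefore increase to the fixed point
$$u_k=\tfrac{1}{2}\bigl( 1+\sqrt{4k+5}\bigr).$$
All these iterates are diagonal. Since $|g(\alp)|\le P$, so is their limit $u_k$. The theorem is now the case $u=u_k$ of (\ref{3.7}), because $2+2\psi(u_k)=2u_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1.4}] The hypothesis on $k$ says that $t\le u_k$. Put $P=(N/t)^{1/k}$ and $R=P^\eta$, with $\eta>0$ small. Then $\calA(P,R)$ has $\gg P$ elements. Let $r(n)$ be the number of representations of $n$ as the sum of the $k$-th powers of $t$ of them. By orthogonality and Theorem \ref{theorem1.3}, we have
$$\sum_{n\le N}r(n)\gg P^t\quad \text{and}\quad \sum_{n\le N}r(n)^2\ll P^{t+\eps}.$$
Cauchy's inequality shows that $r(n)>0$ for $\gg P^{t-\eps}$ values of $n\le N$.
\end{proof}

\section{Sums of three cubes} From now on we take $k=3$, and we put
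$$u=u_3=\tfrac{1}{2}(1+\sqrt{17})=2.56155\ldots \quad \text{and}\quad M=P^{1/7}.$$
Then $u$ is diagonal. Since $u^2=u+4$, we have $u(3-u)=2u-4=7\nu$. Write
$$S=\int_0^1|f^2g^4|\d\alp \quad \text{and}\quad S(\lam)=\int_{\grD(\lam)}|f^2g^4|\d\alp .$$
Lemma \ref{lemma3.2} gives
\begin{equation}\label{4.1}
S(\lam)\lap P^3\lam^{3-u},
\end{equation}
and this is acceptable for Theorem \ref{theorem1.2} when $\lam\le M^u$. For larger $\lam$ we need a sharper version of Lemma \ref{lemma2.3}. The separation of variables used in its proof, and the choice $M=P^{1/7}$, go back to Vaughan (see \cite{Vau1986} and \cite[\S3]{Vau1989}).

\begin{lemma}\label{lemma4.1} Suppose that $M\le X\le P$ and $\kap\ge 1$, and that $b_x=1$ for all $x$. Then
$$\Theta(X,M,\kap;\bfb)\lap \kap^{1-u}+P^{-0.52}.$$
\end{lemma}

\begin{proof} Put $U=X/M$, $H=X/M^3$ and $G(\gam)=G(\gam;U,\kap)$. Note that $H\le M^4$ and $U=HM^2$, and that $U^3=X^2H$. By Lemma \ref{lemma2.1}, the first term in (\ref{2.2}) contributes $\lap \kap^{1-u}$ to $\Theta$. When $H<1$ the sum $F$ is empty, and so we may suppose that $H\ge 1$.\par

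In (\ref{2.3}) we write $y-x=hw^3$ and $z=x+y$, so that
$$4(y^3-x^3)/w^3=h(3z^2+h^2w^6).$$
The new variables satisfy $h\le H$ and $z\le 2X$, and are subject to the condition that $z-hw^3$ and $z+hw^3$ be even integers in $[2,2X]$. We detect this condition by means of the sum $I(\tet)=\sum_{x\le X}e(-2x\tet)$. Thus
$$F(4\bet)=\int_0^1\!\!\int_0^1I(\tet_1)I(\tet_2)F_\bftet(\bet)\d\tet_1\d\tet_2,$$
where
$$F_\bftet(\bet)=\sum_{h\le H}\ \sum_{z\le 2X}e\left(3\bet hz^2+(\tet_1+\tet_2)z\right)\sum_{M<w\le MR}e\left(\bet h^3w^6+(\tet_2-\tet_1)hw^3\right).$$
The integral of $|I(\tet)|$ is $O(\log P)$. By periodicity, it is therefore enough to prove that, uniformly in $\bftet$, one has
\begin{equation}\label{4.2}
\int_0^1G(4\bet)^2|F_\bftet(\bet)|\d\bet \lap X^2(\kap^{1-u}+P^{-0.52}).
\end{equation}
Cauchy's inequality gives $|F_\bftet(\bet)|^2\le D(\bet)E(\bet)$, where
\begin{align*}
D(\bet)&=\sum_{h\le H}\biggl| \sum_{z\le 2X}e\left(3\bet hz^2+(\tet_1+\tet_2)z\right)\biggr|^2,\\
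E(\bet)&=\sum_{h\le H}\biggl| \sum_{M<w\le MR}e\left(\bet h^3w^6+(\tet_2-\tet_1)hw^3\right)\biggr|^2.
\end{align*}
We estimate these sums in terms of the parameter $Q=\min\{H^2,H^{3/2}M\}$. Since $1\le H\le M^4$, we have $1\le Q\le X$.\par

We begin with $D(\bet)$. Put $T=12XH$. Weyl differencing and a divisor estimate yield
$$D(\bet)\lap XH+\sum_{n\le T}\min\{X,\|n\bet\|^{-1}\}.$$
By Dirichlet's theorem, there are coprime integers $a$ and $q$ with $1\le q\le 2T$ and $|q\bet-a|\le 1/(2T)$. When $q\nmid n$ one has $\|n\bet\|\ge \frac{1}{2}\|na/q\|$, and these terms contribute $O(T\log T)$. When $n=qj$ one has $\|n\bet\|=j|q\bet-a|$, and these terms contribute $\lap \min\{XT/q,|q\bet-a|^{-1}\}$. Hence
$$D(\bet)\lap XH+X^2H(q+U^3|q\bet-a|)^{-1}.$$
On considering separately the cases $q\le Q$ and $q>Q$, we deduce that
\begin{equation}\label{4.3}
D(\bet)\lap X^2HQ^{-1}(1+A(\bet)),
\end{equation}
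where
$$A(\bet)=Q\sum_{q\le Q}\frac{1}{q}\sum_{a=1}^q\left(1+U^3\|\bet-a/q\|\right)^{-1}.$$

\par We integrate against $A(\bet)$ by the argument of Br\"udern \cite[Lemma 2]{Bru1988a}. For any $\tet$ and $Z$, one may write
$$|g(4\bet+\tet;U,Z)|^2=\sum_{|n|\le 4U^3}\rho_ne(n\bet),$$
with $|\rho_0|\le U$ and $\sum_n|\rho_n|\le U^2$. The sum over $a$ picks out the integers $n$ divisible by $q$. Hence, by a divisor estimate,
$$\int_0^1|g(4\bet+\tet;U,Z)|^2A(\bet)\d\bet \lap QU^{-3}\sum_{q\le Q}\ \sum_{\substack{|n|\le 4U^3\\ q|n}}|\rho_n|\lap QU^{-3}(QU+U^2).$$
But $Q^2\le H^3M^2=U^3M^{-4}$ and $Q\le H^2=U^2M^{-4}$. It therefore follows from (\ref{2.1}) that
\begin{equation}\label{4.4}
\int_0^1G(4\bet)^2A(\bet)\d\bet \lap UM^{-4}.
\end{equation}

\par We turn to $E(\bet)$. Expand the square, take the sum over $h$ inside, and apply Cauchy's inequality to the sum over the pairs $w_1\ne w_2$. This gives
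$$E(\bet)\lap HM+M\left( HM^2+|E_1(\bet)|\right)^{1/2},$$
where $E_1(\bet)$ is a sum, with unimodular coefficients independent of $\bet$, of the terms
$$e\left(\bet (h_1^3-h_2^3)(w_1^6-w_2^6)\right)$$
with $h_i\le H$, $M<w_i\le MR$, $h_1\ne h_2$ and $w_1\ne w_2$. A divisor estimate shows that each frequency occurs $\lap 1$ times, and so the mean square of $E_1$ is $\lap H^2M^2$. Consequently, the function $B(\bet)=H^{-1/2}M^{-2}|E_1(\bet)|^{1/2}$ satisfies
\begin{equation}\label{4.5}
\int_0^1B(\bet)^4\d\bet \lap M^{-6}.
\end{equation}
Since $H\le M^4$, we have $E(\bet)\lap H^{1/2}M^3(1+B(\bet))$. In combination with the trivial bound $E(\bet)\lap HM^2$, this shows that
\begin{equation}\label{4.6}
E(\bet)\lap M^2H^{-1}Q(1+B(\bet)).
\end{equation}

\par By (\ref{4.3}) and (\ref{4.6}), we have $|F_\bftet|^2\lap X^2M^2(1+A)(1+B)$. As $4-4/u\ge 1$, it follows that
$$|F_\bftet(\bet)|\lap XM\left( 1+A(\bet)+B(\bet)^{4-4/u}\right).$$
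H\"older's inequality, Lemma \ref{lemma2.1} and (\ref{4.5}) give
$$\int_0^1G(4\bet)^2B(\bet)^{4-4/u}\d\bet \le \biggl( \int_0^1G^{2u}\d\gam \biggr)^{1/u}\biggl( \int_0^1B^4\d\bet \biggr)^{1-1/u}\lap UM^{-6+6/u}.$$
On using also (\ref{4.4}) and the case $t=1$ of Lemma \ref{lemma2.1}, we find that the left hand side of (\ref{4.2}) is
$$\lap XMU\left( \kap^{1-u}+M^{-4}+M^{-6+6/u}\right).$$
Here $XMU=X^2$ and $(6-6/u)/7=0.5225\ldots$. This confirms (\ref{4.2}).
\end{proof}

\begin{lemma}\label{lemma4.2} Whenever $\lam\ge 1$ and $\kap\ge 1$, one has
$$S(\lam)\lap \kap M\lam^{-1}S+\lam MP^3\left( \kap^{1-u}+P^{-0.52}\right).$$
\end{lemma}

\begin{proof} We apply Lemma \ref{lemma3.1} with $\phi=f$ and $\grE=\grD(\lam)$. By orthogonality, the mean value $S$ counts the solutions of
$$x_1^3+y_1^3+y_2^3=x_2^3+y_3^3+y_4^3$$
with $x_i\le P$ and $y_j\in \calA(P,R)$. The integral of $|f_{m,w}^2g^4|$ counts a subset of those solutions in which $m|x_1$. A divisor estimate therefore shows that
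$$(\lam P)^2\sum_{m\le P}\int_{\grD(\lam)}|f_{m,w}|^2\d\alp \le \sum_{m\le P}\int_0^1|f_{m,w}^2g^4|\d\alp \lap S.$$
Hence Lemmata \ref{lemma3.1} and \ref{lemma4.1} give
$$\int_{\grD(\lam)}|fg|^2\d\alp \lap \kap MP(\lam P)^{-2}S+MP^2\left( \kap^{1-u}+P^{-0.52}\right).$$
The lemma follows, since $|g|^2\le 2\lam P$ on $\grD(\lam)$.
\end{proof}

The very largest values of $g$ are handled by classical means. Let $\grM$ be the set of $\alp\in [0,1)$ for which there are coprime integers $a$ and $q$ with $1\le q\le P^{3/4}$ and $|q\alp-a|\le P^{-9/4}$, and let $\grm=[0,1)\setminus \grM$. From \cite[Lemma 1]{Vau1986} and the major arc estimates of \cite[Chapter 4]{Vau1997}, one has
\begin{equation}\label{4.7}
\sup_{\alp\in \grm}|f(\alp)|\ll P^{3/4+\eps}\quad \text{and}\quad \int_\grM|f(\alp)|^t\d\alp \ll P^{t-3}\quad (t>4).
\end{equation}
By orthogonality, the sixth moment of $g$ is at most $S$. On $\grm\cap \grD(\lam)$ we have $|f|^2\lap P^{1/2}\lam^{-1}|g|^2$, and thus
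\begin{equation}\label{4.8}
\int_{\grm\cap \grD(\lam)}|f^2g^4|\d\alp \lap P^{1/2}\lam^{-1}S.
\end{equation}
Also, by H\"older's inequality,
\begin{equation}\label{4.9}
\int_\grM|f^2g^4|\d\alp \le \biggl( \int_\grM|f|^6\d\alp \biggr)^{1/3}\biggl( \int_0^1|g|^6\d\alp \biggr)^{2/3}\ll PS^{2/3}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{theorem1.2}] Fix $\del$ with $0<\del<0.01$. The points with $|g|^2\le P$ contribute at most $P^3$ to $S$. When $1\le \lam\le M^u$, it follows from (\ref{4.1}) that
$$S(\lam)\lap P^3M^{u(3-u)}=P^{3+\nu}.$$
When $M^u<\lam\le P^{0.51}$, we apply Lemma \ref{lemma4.2} with $\kap=\lam M^{-1}P^{-\del}$, which exceeds $1$. Since $2<u<3$ and $\nu>1/7$, this gives
$$S(\lam)\lap P^{-\del}S+P^{3+2\del}M^u\lam^{2-u}+MP^3\ll P^{-\del}S+P^{3+\nu+2\del}.$$
When $\lam>P^{0.51}$, we see from (\ref{4.8}) and (\ref{4.9}) that $S(\lam)\lap P^{-\del}S+PS^{2/3}$. On summing over the powers of $2$ in $[1,P]$, we arrive at the bound
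$$S\lap P^{-\del}S+P^{3+\nu+2\del}+PS^{2/3}.$$
Suppose now that $R\le P^\eta$, that $\eta$ is small in terms of $\del$, and that $P$ is large. Then the factor concealed by our notation is at most $\frac{1}{2}P^\del$, and so
$$S\le P^{3+\nu+3\del}+P^{1+\del}S^{2/3}.$$
Hence $S\ll P^{3+\nu+3\del}$. Since $\del$ may be taken arbitrarily small, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1.1}] Put $P=(N/3)^{1/3}$ and $R=P^\eta$, with $\eta>0$ small. There are $\gg P^3$ triples with $x\le P$ and $y,z\in \calA(P,R)$, and each has $x^3+y^3+z^3\le N$. The number of pairs of such triples having the same sum of cubes is $S$. By Cauchy's inequality and Theorem \ref{theorem1.2}, we conclude that $\calN(N)\gg P^6/S\gg P^{3-\nu-\eps}$.
\end{proof}

\section{Six cubes and a biquadrate} We retain the notation of \S4. Observe that Theorem \ref{theorem1.2} may be written in the form $S\lap P^{3+\nu}$, because when $R>P^\eta$ one has trivially $S\le R^{6/\eta}$. The proof of Theorem \ref{theorem1.5} requires an estimate for a slightly higher moment on the minor arcs.

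\begin{lemma}\label{lemma5.1} One has
$$\biggl( \int_\grm|f(\alp)|^2|g(\alp)|^{32/7}\d\alp \biggr)^7\lap P^{25.031}.$$
\end{lemma}

\begin{proof} The points with $|g|^2\le P$ contribute at most $P^{23/7}$ to the integral. Write $\lam=P^l$, with $0\le l\le 1$. A bound of the shape
\begin{equation}\label{5.1}
\int_{\grm\cap \grD(\lam)}|f^2g^4|\d\alp \lap P^{3+\sig}
\end{equation}
shows that $\grD(\lam)$ contributes $\lap P^{(23+7\sig+2l)/7}$. It therefore suffices to establish (\ref{5.1}), for each $l$, with $7\sig+2l\le 2.031$.\par

When $l\le 0.4$, we may take $\sig=(3-u)l$ by (\ref{4.1}), and then
$$7\sig+2l\le 0.4(23-7u)<2.028.$$
When $l\ge 0.519$, we may take $\sig=\nu+\frac{1}{2}-l$ by (\ref{4.8}), and then
$$7\sig+2l=7\nu+3.5-5l<2.029.$$
Finally, when $0.4<l<0.519$, we apply Lemma \ref{lemma4.2} with $\kap=P^{(5l-0.1)/7}$. The three terms in that lemma give for $7\sig+2l$ the respective values
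$$7\nu+0.9,\qquad 1+9l-(u-1)(5l-0.1)\qquad \text{and}\qquad 9l-2.64.$$
The first is less than $2.024$. Since $u-1>3/2$, the second is less than $1.15+1.5l<1.93$. The third is less than $2.031$, and the proof is complete.
\end{proof}

Let $n$ be a large natural number, and put $P=n^{1/3}$, $Y=n^{1/4}$ and $R=P^\eta$, where $\eta$ is a sufficiently small positive number. Write
$$g_4(\alp)=\sum_{y\in \calA(Y,R)}e(\alp y^4),$$
and for measurable $\grE\subseteq [0,1)$ define
$$r(n;\grE)=\int_\grE f(\alp)^2g(\alp)^4g_4(\alp)e(-n\alp)\d\alp .$$
By orthogonality, the number of representations considered in Theorem \ref{theorem1.5} is at least $r(n;[0,1))$.

\begin{lemma}\label{lemma5.2} One has $r(n;\grm)=o(n^{5/4})$.
\end{lemma}

\begin{proof} When $\eta$ is small, one has
$$\int_0^1|g_4(\alp)|^8\d\alp \ll Y^{4.62}.$$
Indeed, Br\"udern and Wooley \cite[Theorem 2]{BW2000} obtain this bound with the exponent $4.594193$. By H\"older's inequality, (\ref{4.7}) and Lemma \ref{lemma5.1}, we find that
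$$|r(n;\grm)|^8\le \Bigl( \sup_{\alp\in \grm}|f(\alp)|\Bigr)^2\biggl( \int_\grm|f|^2|g|^{32/7}\d\alp \biggr)^7\int_0^1|g_4|^8\d\alp \lap P^{1.5+25.031+3.465}.$$
The last exponent is $29.996$, whereas $(n^{5/4})^8=P^{30}$. The lemma follows, since $\eta$ is small.
\end{proof}

Put $L=\log \log n$. Let $\grN$ be the set of $\alp\in [0,1)$ for which there are coprime integers $a$ and $q$ with $1\le q\le L$ and $|\alp-a/q|\le L/n$. Then $\grN\subseteq \grM$.

\begin{lemma}\label{lemma5.3} One has $r(n;\grM\setminus \grN)\ll n^{5/4}L^{-1/27}$.
\end{lemma}

\begin{proof} It follows from \cite[Theorems 4.1 and 4.2]{Vau1997} that $f(\alp)\ll PL^{-1/3}$ on $\grM\setminus \grN$. Hence, by the case $t=17/4$ of (\ref{4.7}),
$$\int_{\grM\setminus \grN}|f|^{9/2}\d\alp \ll P^{3/2}L^{-1/12}.$$
An even moment of a smooth Weyl sum is bounded by the corresponding moment of the complete sum. Thus \cite[Theorem 2]{Vau1986} and the classical theory of \cite[Chapter 2]{Vau1997} give, respectively,
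$$\int_0^1|g|^8\d\alp \ll P^5\quad \text{and}\quad \int_0^1|g_4|^{18}\d\alp \ll Y^{14}.$$
H\"older's inequality now shows that
$$r(n;\grM\setminus \grN)\ll (P^{3/2}L^{-1/12})^{4/9}(P^5)^{1/2}(Y^{14})^{1/18}=n^{5/4}L^{-1/27}.\qedhere$$
\end{proof}

\begin{lemma}\label{lemma5.4} One has $r(n;\grN)\gg n^{5/4}$.
\end{lemma}

\begin{proof} For $j=3$ and $4$, put
$$S_j(q,a)=\sum_{x=1}^qe(ax^j/q)\quad \text{and}\quad v_j(\bet)=\int_0^{n^{1/j}}e(\bet t^j)\d t.$$
When $\alp=a/q+\bet$ lies in $\grN$, write $V_j=q^{-1}S_j(q,a)v_j(\bet)$. By \cite[Theorem 4.1]{Vau1997} and \cite[Lemma 8.5]{Woo1991}, there are positive numbers $C_3$ and $C_4$, depending only on $\eta$, for which
$$f(\alp)-V_3\ll \log P,\quad g(\alp)-C_3V_3\ll \frac{P}{\sqrt{\log P}},\quad g_4(\alp)-C_4V_4\ll \frac{Y}{\sqrt{\log P}}.$$
The measure of $\grN$ is $O(L^3/n)$, and so
$$r(n;\grN)=C_3^4C_4\sum_{q\le L}A_n(q)\int_{-L/n}^{L/n}v_3(\bet)^6v_4(\bet)e(-n\bet)\d\bet +o(n^{5/4}),$$
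where
$$A_n(q)=q^{-7}\sum_{\substack{a=1\\ (a,q)=1}}^qS_3(q,a)^6S_4(q,a)e(-na/q).$$
One has $v_j(\bet)\ll n^{1/j}(1+n|\bet|)^{-1/j}$, and \cite[Theorem 4.2]{Vau1997} shows that $A_n(q)\ll q^{-5/4}$. We may therefore complete both the sum and the integral. The usual evaluation of the singular integral gives
$$r(n;\grN)=C_3^4C_4\frac{\Gamma(4/3)^6\Gamma(5/4)}{\Gamma(9/4)}\grS(n)n^{5/4}+o(n^{5/4}),$$
in which $\grS(n)=\sum_{q=1}^\infty A_n(q)$.\par

The singular series $\grS(n)$ is the product of the $p$-adic densities of solutions, and these are $1+O(p^{-5/4})$ uniformly in $n$. Moreover, the integer $n-1$ is a sum of four cubes modulo $9$, and by the Cauchy--Davenport theorem it is a sum of three cubes modulo every prime. The underlying congruence thus has a solution in which one cube is $1$, both modulo $9$ and modulo each prime. By Hensel's lemma, each $p$-adic density exceeds a positive number depending only on $p$. Hence $\grS(n)\gg 1$, and the lemma follows.
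\end{proof}

Lemmata \ref{lemma5.2}, \ref{lemma5.3} and \ref{lemma5.4} together show that $r(n;[0,1))\gg n^{5/4}$, and this establishes Theorem \ref{theorem1.5}.

\end{document}
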